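\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Hk}{H^{(1)}}
\renewcommand{\d}{\,\mathrm d}
\renewcommand{\i}{\mathrm i}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{lowpart}{Theorem \ref{main} (low energy part)}
\newtheorem*{highpart}{Theorem \ref{main} (high energy part)}
\numberwithin{equation}{section}

\title[Dispersive estimates with multiple diffraction]{Pointwise estimates for the fundamental solutions of Schr\"odinger equations with multiple diffraction: Aharonov--Bohm solenoids and polygonal obstacles}
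\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be the Aharonov--Bohm operator in the plane with finitely many solenoids, or the Dirichlet or Neumann Laplacian outside a non-trapping polygonal obstacle. We prove that the kernel of $e^{-\i tH}$ satisfies
\[
|K(t,x,y)|\le C|t|^{-1},\qquad t\ne0 .
\]
The free decay rate is also obtained for the wave equation. The positions and fluxes of the solenoids are arbitrary, and any number of solenoids or vertices may be collinear. The proof sums the multiple diffraction series, using a class of amplitudes that is preserved when one vertex is integrated out.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main result}

We study the equation $\i\partial_tu=Hu$ in a domain $\Omega\subset\R^2$, for two classical operators whose waves are diffracted at finitely many points.
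\begin{itemize}
\item[(A)] \emph{Solenoids.} Here $\Omega=\R^2\setminus\{a_1,\dots,a_N\}$, and $H$ is the Friedrichs extension of
\[
(-\i\nabla-A)^2,\qquad A(x)=\sum_{j=1}^N\alpha_j\nabla\arg(x-a_j).
\]
Integer fluxes can be gauged away, so we assume $\alpha_j\in\R\setminus\Z$.
\item[(B)] \emph{Polygonal obstacles.} Here $\Omega=\R^2\setminus\mathcal O$ is connected, $\mathcal O$ is a non-empty finite union of disjoint compact polygons, and $H$ is the Dirichlet or the Neumann Laplacian.
\end{itemize}
In case (B), a billiard ray that hits a vertex may be continued as the limit of parallel rays passing on either side of it. We call $\mathcal O$ \emph{non-trapping} if the number of reflections and vertices along such a ray is bounded by a constant (see Section \ref{flat}). Convex polygons are non-trapping. So are polygons that are star-shaped about the origin, because $x\cdot\dot x$ grows at unit rate along a ray and does not decrease at reflections.

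The question is whether the free dispersive estimate
\begin{equation}\label{disp}
\|e^{-\i tH}\|_{L^1\to L^\infty}\le C|t|^{-1},\qquad t\ne0,
\end{equation}
survives repeated diffraction. With one singular point the variables separate and the kernel is explicit. In this way Ford \cite{Fo} proved \eqref{disp} on flat cones, hence in wedges, and Fanelli--Felli--Fontelos--Primo \cite{FFFP} proved it for one solenoid. The corresponding results for the wave equation are in \cite{BFM,FZZ}.

With several singular points, the known estimates are of $L^2$ or Strichartz type. Baskin--Wunsch \cite{BW} obtained local smoothing outside non-trapping polygons, assuming that no ray passes through three vertices. Under the same assumption, Baskin--Marzuola--Wunsch \cite{BMW} deduced Strichartz estimates, global in time for the Dirichlet condition and local in time for the Neumann condition. For several solenoids, Yang \cite{Ya} proved high energy resolvent bounds, and Christiansen--Datchev--Yang \cite{CDY} found the low energy expansion of the cut-off resolvent. Such results do not give pointwise bounds, since a Schr\"odinger wave is diffracted arbitrarily often in an arbitrarily short time. As far as we know, \eqref{disp} was open even for two solenoids and for the exterior of a triangle. Our main result is as follows.

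\begin{theorem}\label{main}
Let $H$ be as in \emph{(A)}, or as in \emph{(B)} with $\mathcal O$ non-trapping.

\noindent\emph{(i)} The operator $e^{-\i tH}$ has an integral kernel with
\[
|K(t,x,y)|\le C|t|^{-1},\qquad t\ne0,\quad\text{a.e. }x,y\in\Omega .
\]
\noindent\emph{(ii)} For every $\psi\in C_0^\infty((0,\infty))$,
\[
\big\|e^{-\i t\sqrt H}\psi(\sqrt H/\Lambda)\big\|_{L^1\to L^\infty}\le C_\psi\Lambda^2(1+\Lambda|t|)^{-\frac12},\qquad t\in\R,\ \Lambda>0 .
\]
\end{theorem}

Both rates are those of the free plane. There is no condition on the total flux, on collinearity, or on the zero energy. Part (i) and \cite{KT} give the next statement, which removes the collinearity assumption of \cite{BMW} and is global in time for both boundary conditions.

\begin{corollary}
Under the assumptions of Theorem \ref{main}, $\|e^{-\i tH}f\|_{L^p(\R;L^q(\Omega))}\lesssim\|f\|_{L^2}$ whenever $\frac1p+\frac1q=\frac12$ and $2<p\le\infty$.
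\end{corollary}

\begin{remark}\rm
Some non-trapping condition is necessary. Suppose that $\Omega$ contains a rectangle $I\times(0,h)$ whose horizontal sides lie on $\partial\Omega$. Take $L^2$-normalized $\chi\in C_0^\infty(I)$ and $\phi\in C_0^\infty((0,h))$, with $\phi$ supported in an interval of length $\epsilon$. Let $v(t)=\chi\otimes e^{\i t\partial^2}\phi$, with the given boundary condition on $(0,h)$. Then $\|e^{-\i tH}v(0)-v(t)\|_2\le t\|\chi''\|_2$. Fix an integer $q$ so large that this is at most $\frac12$ at $t=2h^2/(\pi q)$. At that time the multiplier $e^{-2\pi\i n^2/q}$ is $q$-periodic in $n$, so the support of $v(t)$ has area $O(q\epsilon)$. Hence $\frac12\le|(e^{-\i tH}v(0),v(t))|\le C_q\epsilon\|e^{-\i tH}\|_{L^1\to L^\infty}$ for all small $\epsilon$, and this norm is infinite.
\end{remark}

\subsection{Technical difficulties at aligned vertices}

Our method has a parallel in the work of Cheng--Huang--Huang--Zheng \cite{CHHZ} on $(-\Delta)^m+V$ in high odd dimensions, which develops that of Erdo\u gan--Green \cite{EG}. There a Born term is an integral over broken lines, with phase $\lambda\sum|x_j-x_{j+1}|$. Oscillation at a vertex yields a negative power of $\lambda$, at the cost of a \emph{line singularity}, which blows up when the two adjacent segments are aligned. A long chain carries many such singularities. The idea of \cite{CHHZ} is to find an ``admissible'' class of integrands that is reproduced when a single vertex is integrated out. An estimate for one vertex then controls chains of every length.

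Diffraction has the same structure. A wave of frequency $\lambda$ that reaches a singular point and leaves it at an angle $\theta$ from the incoming segment is multiplied, to leading order, by terms of the form
\[
\lambda^{-\frac12}(\theta^2-\pi^2)^{-1}.
\]
This is a line singularity, and three new difficulties appear. First, its order is $1=n-1$, the first exponent that is not integrable in \cite{CHHZ}, and the vertices are fixed, so $\theta=\pm\pi$ does occur. Second, the series is infinite, so each vertex may cost only a fixed constant. Third, the two end segments have arbitrary lengths, and the shadow boundaries they create have unrelated widths.

We therefore use no lemma of \cite{CHHZ}, though our strategy is similar. A vertex is treated as a Cauchy integral acting on an amplitude, and the admissible amplitudes are those that look like a bump of \emph{some} width (Lemma \ref{admissible}). The series itself is not new. It goes back to Sommerfeld for one vertex, to \v S\v tov\'\i\v cek \cite{St} for two solenoids, and to Hannay--Thain \cite{HT} for polygons; see also \cite{BPS,FHH} for aligned vertices. Our contribution is its justification for all configurations satisfying condition \eqref{G} below, and a bound that is summable and uniform in $x$ and $y$.

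\subsection{Plan of the paper}

Write $R(z)=(H-z)^{-1}$ and $R^+(\lambda)=R(\lambda^2+\i0)$. We start from Stone's formula
\begin{equation}\label{stone}
F(\sqrt H)=\frac1{\pi\i}\int_0^\infty F(\lambda)\big(R^+(\lambda)-R^+(\lambda)^*\big)\lambda\d\lambda,\qquad F\in C_0((0,\infty)),
\end{equation}
where $F$ has compact support. It holds in the weak sense on any interval to which the resolvent extends continuously. A Hermitian kernel may be subtracted from $R^+$ without changing \eqref{stone}.

We call $e^{\i\lambda L}b(\lambda)$, with $L\ge0$, an \emph{outgoing symbol of size $c$} on an interval if there
\[
|b^{(l)}(\lambda)|\le c\lambda^{-l}(1+\lambda L)^{-\frac12},\qquad l=0,1,2 .
\]
Let $\cN(F)$ be the supremum of $|\int F(\lambda)u(\lambda)\lambda\d\lambda|$ over all $u$ such that $u$ or $\bar u$ is an outgoing symbol of size $1$ on $(0,\infty)$. Clearly $\cN(\psi F)\lesssim\cN(F)$ if $|\psi^{(l)}|\lesssim\lambda^{-l}$ for $l\le2$. We prove the following two statements.

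\begin{lowpart}
For every $\lambda_0>0$ and all $F$ supported in $(0,2\lambda_0]$, we have $\|F(\sqrt H)\|_{L^1\to L^\infty}\le C_{\lambda_0}\cN(F)$.
\end{lowpart}

\begin{highpart}
There is $\lambda_0>0$ such that $\|F(\sqrt H)\|_{L^1\to L^\infty}\le C\cN(F)$ for all $F$ supported in $[\lambda_0,\infty)$.
\end{highpart}

A partition of unity gives the same bound for every $F$. Theorem \ref{main} then follows from Lemma \ref{osc}. For part (i) we let the cut-off in that lemma tend to $1$, and use that $0$ is not an eigenvalue, since a covariantly constant function is not in $L^2(\Omega)$.

Section \ref{prelim} collects the preliminaries and states the resolvent expansion, Proposition \ref{expansion}. Sections \ref{low} and \ref{high} prove the low and the high energy part. Section \ref{scheme} proves Proposition \ref{expansion}, independently of Sections \ref{low} and \ref{high}.

\subsection{Notations}

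We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$. Constants may depend on $H$, but not on $x,y,t,\lambda$. The symbols $J_\nu$, $\Hk_\nu$, $K_\nu$ denote the usual Bessel functions. Inner products are linear in the first argument, and
\[
\Sigma=\{\lambda\ne0:\ -\tfrac\pi8\le\arg\lambda\le\tfrac{5\pi}8\}.
\]

\section{Preliminaries}\label{prelim}

\subsection{Flat surfaces and routes}\label{flat}

Let $M$ be a connected, oriented, complete surface that is flat outside a finite set $P$, and is isometric near each $p\in P$ to a cone of angle $\gamma_p$. Let $\mathcal L$ be a flat Hermitian line bundle over $M^\circ=M\setminus P$. We denote by $H_M$ the Friedrichs extension of $\nabla^*\nabla$ from $C_0^\infty(M^\circ;\mathcal L)$.

In case (A) we take $M=\R^2$ and $P=\{a_1,\dots,a_N\}$, so $H_M=H$. In case (B), $M$ consists of two copies of $\overline\Omega$ glued along the boundary, $P$ is the set of vertices, and $\mathcal L$ is trivial. Then $H$ is the restriction of $H_M$ to the functions that are odd (Dirichlet) or even (Neumann) under the exchange of the copies; see \cite{BMW}.

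A \emph{segment} $\sigma$ is a directed geodesic of length $|\sigma|>0$ whose interior avoids $P$. It is a \emph{saddle connection} if both its ends are in $P$. Suppose that $\sigma$ ends at $p\in P$ and that $e$ is a direction at $p$. Let $\Theta(\sigma,e)$ be the set of $\theta\in\R$ such that the counterclockwise rotation by $\theta$ about $p$ takes the direction pointing back along $\sigma$ to $e$. This is a coset of $\gamma_p\Z$. Let $\sigma^\pm$ be the direction $e$ with $\pm\pi\in\Theta(\sigma,e)$. Thus $\sigma^+$ continues the parallel rays that pass to the right of $p$, and $\sigma^-$ those that pass to the left. The junction $(\sigma,e)$ is \emph{aligned} if $e\in\{\sigma^+,\sigma^-\}$.

A \emph{route} from $y$ to $x$ is a sequence $\Gamma=(\sigma_0,\dots,\sigma_k)$ of segments, $k\ge0$, starting at $y$ and ending at $x$, where $\sigma_{j-1}$ ends and $\sigma_j$ starts at a point $p_j\in P$. We assume that for some $n_0$,
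\begin{equation}\label{G}\tag{G}
\begin{gathered}
\text{any two points of $M$ are joined by at most $n_0$ segments, and}\\
\text{a route whose junctions are all aligned has at most $n_0$ junctions.}
\end{gathered}
\end{equation}
In case (A) this holds with $n_0=N$. In case (B), non-trapping means that a route whose junctions are all aligned has a bounded number of junctions and of crossings of edges. This implies \eqref{G}. Indeed, by unfolding, a segment is determined by its ends, its initial sheet, and the list of edges it crosses.

By \eqref{G} there are finitely many saddle connections. Put $r_j=|\sigma_j|$ and $L_\Gamma=\sum r_j$. Let $n(\Gamma)$ be the number of non-aligned junctions among those at $p_2,\dots,p_{k-1}$; each of them joins two saddle connections. Then
\begin{equation}\label{count}
\#\{\text{routes from $y$ to $x$ with $k$ junctions}\}\le n_0^{k+1}|P|^k,\qquad n(\Gamma)\ge\frac{k-2}{n_0+1}-1 .
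\end{equation}

\subsection{The resolvent expansion}

\begin{proposition}\label{expansion}
Assume \eqref{G}. To each route $\Gamma$ from $y\in M^\circ$ to $x\in M^\circ$ one can attach a holomorphic function $G_\Gamma:\Sigma\to\operatorname{Hom}(\mathcal L_y,\mathcal L_x)$ with the following properties, where $C_0$ and $\kappa_0$ depend only on $M$ and $\mathcal L$.

\noindent\emph{(i)} $|e^{-\i\lambda L_\Gamma}G_\Gamma(\lambda)|\le C_0^{k+1}|\lambda|^{-n(\Gamma)/2}|\lambda L_\Gamma|^{-1/2}$.

\noindent\emph{(ii)} If $k\le1$ and $|\lambda|L_\Gamma\le1$, then $|\lambda G_\Gamma'(\lambda)|\le C_0$.

\noindent\emph{(iii)} For $\kappa>\kappa_0$, the kernel of $(H_M+\kappa^2)^{-1}$ is $\sum_\Gamma G_\Gamma(\i\kappa)$. If there is no saddle connection, one can take $\kappa_0=0$.
\end{proposition}

\subsection{Hankel functions}

Fix $\lambda_0,\rho>0$ and $\beta\in[0,1)$. For $m\in\Z$ and $r,r'\ge\rho$, put $\nu_m=|m-\beta|$, $z=\lambda\rho$, and
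\begin{gather*}
\mu_m(\lambda)=-\frac{z\,(\Hk_{\nu_m})'(z)}{\Hk_{\nu_m}(z)},\qquad
h_m(\lambda,r)=\frac{\Hk_{\nu_m}(\lambda r)}{\Hk_{\nu_m}(z)},\\
Z(\lambda;r,r')=\frac\i4J_0(z)\frac{\Hk_0(\lambda r)\Hk_0(\lambda r')}{\Hk_0(z)} .
\end{gather*}
Note that $Z(\i\lambda;r,r')$ is real and symmetric in $r,r'$ for $\lambda>0$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{hankel}
For small $\epsilon>0$ these functions are holomorphic in
\[
S=\{0<|\lambda|\le8\lambda_0,\ -\epsilon\le\arg\lambda\le\tfrac\pi2+\epsilon\},
\]
and the following hold there, uniformly in $m,r,r'$.

\noindent\emph{(i)} $\sup_m|\mu_m-\nu_m|$ is bounded and tends to $0$ as $\lambda\to0$. For $\lambda>0$, $\Im\mu_m<0$.

\noindent\emph{(ii)} $|e^{-\i\lambda r}h_m(\lambda,r)|\lesssim2^{-\nu_m}(1+|\lambda|r)^{-1/2}$ for $r\ge2\rho$.

\noindent\emph{(iii)} $|J_{\nu_m}(z)\Hk_{\nu_m}(z)|\lesssim1$ if $\nu_m>0$.

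\noindent\emph{(iv)} With $L=r+r'$, we have $|e^{-\i\lambda L}Z|\lesssim|\lambda L|^{-1/2}$ if $|\lambda|L\ge1$, and $|\lambda\partial_\lambda Z|\lesssim1$ if $|\lambda|L\le1$.
\end{lemma}

\subsection{Outgoing symbols and oscillatory integrals}

Part (ii) of the next lemma removes the logarithms that are typical of dimension two.

\begin{lemma}\label{symbol}
Let $0<\epsilon\le\frac\pi8$, and restrict $|\lambda|$ to an interval $(\lambda_-,\lambda_+)\subset(0,\infty)$. In each case below, the function named is an outgoing symbol of size $C_\epsilon c$ on $(2\lambda_-,\lambda_+/2)$.

\noindent\emph{(i)} The function $e^{\i\lambda L}b(\lambda)$, if $b$ is holomorphic and $|b|\le c(1+|\lambda|L)^{-1/2}$ for $|\arg\lambda|\le\epsilon$.

\noindent\emph{(ii)} The function $u(\lambda)-u(\i\lambda)$, if $u$ is holomorphic for $-\epsilon\le\arg\lambda\le\frac\pi2+\epsilon$ and satisfies there
\[
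|e^{-\i\lambda L}u|\le c|\lambda L|^{-\frac12}\ \text{ when }|\lambda|L\ge1,\qquad|\lambda u'|\le c\ \text{ when }|\lambda|L\le1 .
\]
\end{lemma}

\begin{proof}
Part (i) is Cauchy's estimate. For (ii) we apply (i) to $b=e^{-\i\lambda L}(u(\lambda)-u(\i\lambda))$. When $|\lambda|L\le1$, integrate $u'$ along the circular arc from $\lambda$ to $\i\lambda$. When $|\lambda|L\ge1$, estimate the two terms separately, using $|e^{-(1+\i)\lambda L}|\le1$.
\end{proof}

\begin{lemma}\label{osc}
Let $\psi\in C_0^\infty((0,\infty))$. If $|\psi^{(l)}|\lesssim\lambda^{-l}$ for $l\le2$, then $\cN(e^{-\i t\lambda^2}\psi)\lesssim|t|^{-1}$, independently of the support of $\psi$. Moreover $\cN(e^{-\i t\lambda}\psi(\lambda/\Lambda))\le C_\psi\Lambda^2(1+\Lambda|t|)^{-1/2}$.
\end{lemma}

\begin{proof}
For the first bound, rescale to $|t|=1$ and decompose into dyadic pieces $\lambda\in[\Lambda/2,2\Lambda]$. Each piece is trivially $O(\Lambda^2)$. If $\Lambda>1$ and $L\in[\Lambda/2,8\Lambda]$, van der Corput's lemma gives $O(\Lambda(\Lambda L)^{-1/2})=O(1)$, and there are boundedly many such pieces. For the other $\Lambda>1$, the derivative of the phase has modulus at least $\Lambda/2$, and two integrations by parts give $O(\Lambda^{-2})$.

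For the second bound, one integration by parts gives $\Lambda^2(1+\Lambda L)^{-1/2}(1+\Lambda|t\mp L|)^{-1}$. Either $L$ or $|t\mp L|$ is at least $|t|/2$.
\end{proof}

\section{The proof of Theorem \ref{main} (low energy part)}\label{low}

Finer expansions of the cut-off resolvent are known \cite{CD,CDY}. We need uniformity in $x$ and $y$ instead, and give a direct argument.

\subsection{Reduction to a disc}

The heat kernel satisfies $|e^{-H}(x,y)|\lesssim e^{-c|x-y|^2}$. This is the diamagnetic inequality \cite{MOR} in case (A), domain monotonicity in the Dirichlet case, and \cite[Theorem 3.2.9]{Da} in the Neumann case. Hence $\sum_Q\|1_Qe^{-H}f\|_2\lesssim\|f\|_1$, where $Q$ runs over a tiling by unit squares. Write $F(\sqrt H)=e^{-H}\tilde F(\sqrt H)e^{-H}$ with $\tilde F=e^{2\lambda^2}F$, so that $\cN(\tilde F)\lesssim\cN(F)$. It is then enough to show
\begin{equation}\label{local}
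|(F(\sqrt H)f,g)|\lesssim\cN(F)
\end{equation}
for $L^2$-normalized $f,g$, each supported in a disc of radius $1$.

Choose $\rho_0>1$ with $\R^2\setminus\Omega\subset\{|x|<\rho_0/2\}$, and use polar coordinates $(r,\theta)$. After a gauge transformation, $A=\beta\nabla\theta$ for $r\ge\rho_0$, with $\beta\in[0,1)$. In case (B) we put $A=0$ and $\beta=0$. A unit disc meets at most one of the annuli $\{\rho\le r\le2\rho\}$ with $\rho\in\{\rho_0,4\rho_0,16\rho_0\}$. We fix one of these $\rho$ for which neither disc meets the annulus.

Let $B=\Omega\cap\{r<\rho\}$, which is connected. Let $\mathcal H$ be the space of restrictions to $B$ of the form domain of $H$, and $\mathcal H^*$ its antidual. For $u\in\mathcal H$ let $u_m=\frac1{2\pi}\int u(\rho,\theta)e^{-\i m\theta}\d\theta$. Define $\cQ(\lambda):\mathcal H\to\mathcal H^*$ by the form
\[
\int_B\Big((\nabla-\i A)u\cdot\overline{(\nabla-\i A)v}-\lambda^2u\bar v\Big)\d x+2\pi\sum_m\mu_m(\lambda)u_m\overline{v_m}.
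\]
Let $\delta=1$ in the Neumann case and $\delta=0$ otherwise. In the Neumann case, $1\otimes1$ denotes the map $\ell\mapsto\ell(1)1$.

\begin{lemma}\label{reduced}
For small $\epsilon>0$, $|\arg\lambda|\le\epsilon$ and $0<|\lambda|\le8\lambda_0$,
\[
\cQ(\lambda)^{-1}=\mathcal G(\lambda)+\delta\,\tfrac\i4J_0(\lambda\rho)\Hk_0(\lambda\rho)\,1\otimes1,
\]
where $\mathcal G(\lambda):\mathcal H^*\to\mathcal H$ is holomorphic and uniformly bounded.
\end{lemma}

\begin{proof}
Define $\cQ(0)$ by putting $\mu_m(0)=\nu_m$. The maps $\mathcal H\to L^2(B)$ and $\mathcal H\to L^2(\{r=\rho\})$ are compact. Near a solenoid this follows from the bound on $|u|$ in $H^1$. By Lemma \ref{hankel}(i), $\cQ(\lambda)$ is therefore Fredholm of index $0$, and $\cQ(\lambda)\to\cQ(0)$ in norm as $\lambda\to0$.

Let $\lambda>0$ and $\cQ(\lambda)u=0$. The imaginary part of the form shows that all $u_m$ vanish. The extension of $u$ by zero then solves $Hu=\lambda^2u$ in $\Omega$, so $u=0$ by unique continuation. Thus $\cQ(\lambda)$ is invertible near every compact subset of $(0,8\lambda_0]$, and it remains to treat small $\lambda$.

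A null vector of $\cQ(0)$ is covariantly constant in $B$. It vanishes in case (A), because $\alpha_1\notin\Z$, and also in the Dirichlet case. So $\cQ(0)$ is invertible when $\delta=0$, and the claim follows.

In the Neumann case write $\mathcal H=\mathbb C1\oplus\{u_0=0\}$. The first diagonal entry of $\cQ(\lambda)$ is $2\pi\mu_0-\lambda^2|B|$, and $|\mu_0|\sim|\log|\lambda||^{-1}$. The second has a bounded inverse, and the off-diagonal entries are $O(|\lambda|^2)$. Hence $\cQ(\lambda)^{-1}=(2\pi\mu_0)^{-1}1\otimes1+O(1)$. Finally, $z(\Hk_0)'(z)=\frac{2\i}\pi+O(|z^2\log z|)$ gives $(2\pi\mu_0)^{-1}=\frac\i4J_0(z)\Hk_0(z)+O(1)$.
\end{proof}

\subsection{Estimate for the resolvent}

Let $R_D$ be the resolvent of the Dirichlet problem in $\{r>\rho\}$, extended by zero. Define
\begin{align*}
\ell_f(v)&=\int_Bf\bar v\d x+\sum_m\overline{v_m}\int_{r>\rho}f\,h_m(\lambda,r)e^{-\i m\theta}\d x,\\
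\ell_g^\sharp(u)&=\int_Bu\bar g\d x+\sum_mu_m\int_{r>\rho}\bar g\,h_m(\lambda,r)e^{\i m\theta}\d x .
\end{align*}
Let $0<\arg\lambda\le\epsilon$ and $u=R(\lambda^2)f$. For $r>\rho$ we have $u=R_D(\lambda^2)f+\sum u_mh_me^{\i m\theta}$. Test the equation for $u$ against $v\in\mathcal H$, extended to $r>\rho$ by $\sum v_m\overline{h_m}e^{\i m\theta}$. This gives $\cQ(\lambda)(u|_B)=\ell_f$, and therefore
\begin{equation}\label{krein}
(R(\lambda^2)f,g)=(R_D(\lambda^2)f,g)+\ell_g^\sharp\big(\mathcal G(\lambda)\ell_f\big)+\delta\iint Z(\lambda;r\vee\rho,r'\vee\rho)f(y)\overline{g(x)}\d x\d y .
\end{equation}
Here $r=|x|$, $r'=|y|$, and $\vee$ denotes the maximum. We treat the three terms separately.

If $f$ is supported in $B$, put $d_f=0$. Otherwise let $d_f$ be the distance from the origin to the centre of its disc. Lemma \ref{hankel}(ii) gives $\|e^{-\i\lambda d_f}\ell_f\|\lesssim(1+|\lambda|d_f)^{-1/2}$, and likewise for $\ell_g^\sharp$. By Lemmas \ref{reduced} and \ref{symbol}(i), the second term of \eqref{krein} is an outgoing symbol of bounded size on $(0,4\lambda_0)$, with $L=d_f+d_g$.

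By Lemmas \ref{hankel}(iv) and \ref{symbol}(ii), the kernel in the third term is an outgoing symbol of bounded size plus the Hermitian kernel $Z(\i\lambda)$.

The first term vanishes unless both discs lie in $\{r>2\rho\}$. In that case separation of variables gives
\[
R_D(\lambda^2)(x,y)=R_\beta(\lambda^2)(x,y)-\frac\i4\sum_mJ_{\nu_m}(z)\Hk_{\nu_m}(z)h_m(\lambda,r)h_m(\lambda,r')e^{\i m(\theta-\theta')},
\]
where $R_\beta$ is the resolvent for one solenoid of flux $\beta$ at the origin, or the free resolvent if $\beta=0$. By Lemma \ref{hankel}(ii) and (iii), the terms with $\nu_m>0$ add up to an outgoing symbol of bounded size with $L=r+r'$. A term with $\nu_m=0$ equals $Z$, which was treated above. For $R_\beta$ there is no saddle connection, and there are at most two routes, both with $k\le1$. By Proposition \ref{expansion}, analytic continuation and Lemma \ref{symbol}(ii), the kernel of $R_\beta^+(\lambda)-R_\beta(-\lambda^2)$ is a sum of at most two outgoing symbols of bounded size. The operator $R_\beta(-\lambda^2)$ is self-adjoint.

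All three terms extend continuously to $\lambda\in(0,4\lambda_0)$. Insert them in \eqref{stone}, together with the same terms for the pair $(g,f)$. The Hermitian kernels cancel, and $\|f\|_1+\|g\|_1\lesssim1$. This proves \eqref{local}.\qed

\section{The proof of Theorem \ref{main} (high energy part)}\label{high}

It suffices to prove the estimate for $H_M$, and the argument applies to every surface satisfying \eqref{G}. Put $\lambda_1=\lambda_0/4$ and $c_\Gamma=C_0^{k+1}\lambda_1^{-n(\Gamma)/2}$. By \eqref{count} we can choose $\lambda_1>1+\kappa_0$ so large that
\begin{equation}\label{sum}
\sup_{x,y}\sum_\Gamma c_\Gamma<\infty,
\end{equation}
and so that $\lambda_1|\sigma|>1$ for every saddle connection $\sigma$.

By Proposition \ref{expansion}(i), the series $G(\lambda;x,y)=\sum_\Gamma G_\Gamma(\lambda)$ converges uniformly for $\lambda\in\Sigma$ with $\Im\lambda\ge0$ and $|\lambda|\ge\lambda_1$. Its sum is $O(\operatorname{dist}(x,y)^{-1/2})$, which is locally integrable. By Proposition \ref{expansion}(iii) and analytic continuation, $G$ is the kernel of $(H_M-\lambda^2)^{-1}$ in the interior of this region, and it is continuous up to the real axis. So \eqref{stone} applies, with $R^+(\lambda)$ replaced by the kernel
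\[
G(\lambda;x,y)-G(\i\lambda;x,y)=\sum_\Gamma\big(G_\Gamma(\lambda)-G_\Gamma(\i\lambda)\big).
\]
Each $G_\Gamma$ satisfies the hypotheses of Lemma \ref{symbol}(ii) for $|\lambda|>\lambda_1$, with $L=L_\Gamma$ and $c\lesssim c_\Gamma$. Indeed, the case $|\lambda|L_\Gamma\le1$ can occur only if $k\le1$, and then Proposition \ref{expansion}(ii) applies. Hence each summand is an outgoing symbol of size $Cc_\Gamma$ on $(\lambda_0/2,\infty)$. By \eqref{sum}, the kernel of $F(\sqrt{H_M})$ is bounded by $C\cN(F)$.\qed

\section{A vertex by vertex scheme for the diffraction series}\label{scheme}

In this section we prove Proposition \ref{expansion}. A wave travelling along a segment is written as a superposition of plane waves with complex directions. Its \emph{amplitude} is a function on a fixed contour, with values in the one-dimensional space of parallel sections along the segment. Propagation multiplies the amplitude by an exponential, and diffraction applies a Cauchy integral to it.

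\subsection{The diffraction operators}

Let $\cC$ be the curve $s=s(\tau)$, $\tau\in\R$, defined by $\sinh(s/2)=e^{\i\pi/8}\tau$ and $s(0)=0$. Then
\[
\cosh s-1=2e^{\i\pi/4}\tau^2,\qquad s'(\tau)=2e^{\i\pi/8}(1+e^{\i\pi/4}\tau^2)^{-1/2}.
\]
So $\cC$ is a graph over $\R$ with slope at most $\tan\frac\pi8$, it lies in $|\Im s|<\frac\pi4$, and $|s'(\tau)|\sim(1+|\tau|)^{-1}$. For functions on $\cC$, a prime denotes $\mathrm d/\mathrm ds$. Put $E_r(s)=e^{\i\lambda r(\cosh s-1)}$. For $\lambda\in\Sigma$ and $r>0$,
\begin{equation}\label{Er}
|E_r|\le e^{-c|\lambda|r\tau^2},\qquad|E_r'|\lesssim|\lambda|r(|\tau|+\tau^2)e^{-c|\lambda|r\tau^2},\qquad\|E_r\|_{L^1(\cC)}\lesssim(|\lambda|r)^{-1/2}.
\end{equation}

We use the theorem on Cauchy integrals along Lipschitz graphs \cite{Ca,CMM} in the following form. The operators
\[
C_\eta f(s)=\frac1{2\pi}\int_\cC\frac{f(s')\d s'}{\eta+\i(s-s')},\qquad\eta\in\R\setminus\{0\},
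\]
are uniformly bounded on $L^2(\cC)$, they converge strongly as $\eta\to\pm0$, and $C_{+0}-C_{-0}=I$.

For a junction $(\sigma,e)$ at $p$, let $\Pi_\theta$ be parallel transport along the arc of angle $\theta$ about $p$, and define
\begin{equation}\label{T}
T_{\sigma,e}f(s)=\int_\cC\sum_{\theta\in\Theta(\sigma,e)}\frac{\Pi_\theta f(s')}{(\theta+\i(s-s'))^2-\pi^2}\d s' .
\end{equation}
The term with index $\theta$ equals $\Pi_\theta(C_{\theta-\pi}-C_{\theta+\pi})f$. If $\theta=\pm\pi$, it is understood as the limit as $|\theta|\downarrow\pi$, that is, from the shadow side. The transpose of $T_{\sigma,e}$ for the pairing $\int_\cC f_1f_2\d s$ has the same form, with $\Theta$ replaced by $-\Theta$.

\begin{lemma}\label{Tlemma}
Let $T$ be $T_{\sigma,e}$ or its transpose.

\noindent\emph{(i)} For arcs $I,J\subset\cC$ of length $1$, we have $\|1_IT1_J\|_{L^2\to L^2}\le Ce^{-c\operatorname{dist}(I,J)}$, where $C,c>0$ do not depend on $\sigma$ and $e$. Also $(Tf)'=Tf'$ for $f\in H^1(\cC)$.

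\noindent\emph{(ii)} If the junction is not aligned, then $\|Tf\|_\infty+\|(Tf)'\|_\infty\le C_{\sigma,e}\|f\|_1$.

\noindent\emph{(iii)} Let $e'\to e$ from the right (upper sign) or from the left (lower sign). Then, for $f\in L^2(\cC)$,
\[
T_{\sigma,e'}f\longrightarrow T_{\sigma,e}f-1_{\{e=\sigma^\pm\}}\Pi_{\pm\pi}f\qquad\text{in }L^2(\cC).
\]
\end{lemma}

\begin{proof}
Let $\gamma=\gamma_p$, and let $e^{2\pi\i\alpha}$, $0\le\alpha<1$, be the holonomy about $p$. Up to a unimodular factor, the kernel in \eqref{T} is $D(\theta_0+\i(s-s'))$, where $\theta_0\in\Theta(\sigma,e)$ and
\[
D(\zeta)=\sum_{m\in\Z}\frac{e^{2\pi\i\alpha m}}{(\zeta+m\gamma)^2-\pi^2}=\frac1{2\gamma}\Big(\Xi\Big(\frac{\zeta-\pi}\gamma\Big)-\Xi\Big(\frac{\zeta+\pi}\gamma\Big)\Big).
\]
Here $\Xi(w)=e^{\i\pi(1-2\alpha)w}/\sin\pi w$ if $\alpha>0$, and $\Xi(w)=\cot\pi w$ if $\alpha=0$. Thus $D$ has at most simple poles, located in $\pm\pi+\gamma\Z$, and $|D|$ is $\gamma$-periodic. In both cases $|D|+|D'|\lesssim e^{-c|\Im\zeta|}$ for $|\Im\zeta|\ge\frac12$.

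Suppose first that the junction is not aligned. If $\operatorname{dist}(I,J)\ge1$, the bound in (i) follows from this decay. Otherwise the kernel on $I\times J$ is a bounded function plus a bounded number of kernels of operators $C_\eta$, with bounded coefficients. The identity $(Tf)'=Tf'$ follows by integration by parts. Since the slope of $\cC$ is less than $1$, we have $|\eta+\i(s-s')|\gtrsim|\eta|$ on $\cC\times\cC$. So the argument of $D$ stays away from the poles, which gives (ii).

If $e'$ is slightly to the right of $e$, all the angles $\theta$ are slightly decreased. The angle $-\pi$ is then approached from the shadow side, as in the definition of $T_{\sigma,e}$. The angle $\pi$ is approached from the other side, which changes $C_{+0}$ to $C_{-0}=C_{+0}-I$. The sum of the remaining terms converges in norm. This proves (iii) with the upper sign, and the lower sign is symmetric. Finally, (iii) extends (i) to aligned junctions.
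\end{proof}

\subsection{Admissible amplitudes}

For $0<w\le1$ put
\[
\|f\|_w=\sup_I\Big(w^{-1/2}\|f\|_{L^2(I)}+w^{1/2}\|f'\|_{L^2(I)}\Big),\qquad[f]=\inf_{0<w\le1}\|f\|_w,
\]
where $I$ runs over the arcs of length $1$. We call $f$ \emph{admissible} if $[f]<\infty$. The functional $[\,\cdot\,]$ is not a norm, but we never apply it to a sum. The infimum allows the width $w$ to change at every step.

\begin{lemma}\label{admissible}
Uniformly in $\lambda\in\Sigma$, $r>0$, and the operators $T$ of Lemma \ref{Tlemma},
\[
\|f\|_\infty\lesssim[f],\qquad[fg]\lesssim[f][g],\qquad[E_r]\lesssim1,\qquad[T(E_rf)]\lesssim[f].
\]
If the junction $(\sigma,e)$ is not aligned, then also $[T(E_rf)]\le C_{\sigma,e}(|\lambda|r)^{-1/2}[f]$.
\end{lemma}

\begin{proof}
The first bound follows from $\|f\|_{L^\infty(I)}^2\lesssim\|f\|_{L^2(I)}^2+\|f\|_{L^2(I)}\|f'\|_{L^2(I)}$. If $w\le w'$, the product rule gives
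\[
\|fg\|_w\le\|f\|_w\|g\|_\infty+\|f\|_\infty\|g\|_{w'}\lesssim\|f\|_w\|g\|_{w'},
\]
which proves the second. The third follows from \eqref{Er} with $w=\min\{1,(|\lambda|r)^{-1/2}\}$. Lemma \ref{Tlemma}(i) gives $\|T(E_rf)\|_w\lesssim\|E_rf\|_w$ for each $w$, and the fourth follows. For the last bound take $w=1$, and use Lemma \ref{Tlemma}(ii) together with $\|E_rf\|_1\le\|E_r\|_1\|f\|_\infty$.
\end{proof}

For a route $\Gamma=(\sigma_0,\dots,\sigma_k)$, let $T_j$ be the operator \eqref{T} of the junction at $p_j$. We define
\begin{equation}\label{GGamma}
G_\Gamma(\lambda)=\frac{e^{\i\lambda L_\Gamma}}{4\pi}\int_\cC E_{r_k}T_kE_{r_{k-1}}\cdots E_{r_1}T_1E_{r_0}\d s,
\end{equation}
where parallel transport along the segments is understood. By \eqref{Er} this is holomorphic in $\lambda\in\Sigma$.

\begin{proof}[Proof of Proposition \ref{expansion}(i) and (ii)]
Choose $j$ with $r_j$ maximal, so that $r_j\ge L_\Gamma/(k+1)$. By transposition, the integral in \eqref{GGamma} equals $\int_\cC E_{r_j}f^-f^+\d s$, where
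\[
f^-=T_jE_{r_{j-1}}\cdots T_1E_{r_0},\qquad f^+=T_{j+1}^{t}E_{r_{j+1}}\cdots T_k^tE_{r_k},
\]
and an empty product is $1$. We eliminate the vertices one at a time from the two ends, using Lemma \ref{admissible}. Each step costs a fixed constant. A non-aligned junction between two saddle connections gains a further factor $|\lambda|^{-1/2}$, with a uniform constant because there are only finitely many such junctions. Hence
\[
\|f^-\|_\infty\|f^+\|_\infty\le C^{k}|\lambda|^{-n(\Gamma)/2}.
\]
The bound $\|E_{r_j}\|_1\lesssim(k+1)^{1/2}|\lambda L_\Gamma|^{-1/2}$ now gives (i).

For (ii), let $\lambda\partial_\lambda$ fall on a factor $e^{\i\lambda r_j}E_{r_j}=e^{\i\lambda r_j\cosh s}$, and split the integral at this $j$. Since $|\lambda|r_j\le1$,
\[
\|\lambda r_j\cosh s\,E_{r_j}\|_1\lesssim\int_\R|\lambda|r_j(1+|\tau|)e^{-c|\lambda|r_j\tau^2}\d\tau\lesssim1,
\]
and $f^\pm$ are bounded as before.
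\end{proof}

\subsection{Identification with the Green function}

It remains to prove Proposition \ref{expansion}(iii). Let $\lambda=\i\kappa$. Fix $y\in M^\circ$, and identify $\mathcal L_y$ with $\mathbb C$. Let $G(x)=\sum_\Gamma G_\Gamma(\i\kappa)$, summed over the routes from $y$ to $x$.

\medskip\noindent\emph{Step 1: grouping the routes.}
Let $\mathcal S$ be the finite set of segments that start in $P\cup\{y\}$ and end in $P$. For $\sigma\in\mathcal S$, sum over the routes from $y$ with last segment $\sigma$ to define
\[
g_\sigma=\frac1{4\pi}\sum_\Gamma e^{-\kappa L_\Gamma}E_{r_k}T_k\cdots T_1E_{r_0}.
\]
By \eqref{count} and Lemma \ref{admissible}, the series converges for $\kappa>\kappa_0$, with $\kappa_0$ independent of $y$, and $|g_\sigma|\lesssim|E_{|\sigma|}|$. If there is no saddle connection, the sum is finite and any $\kappa>0$ will do. From now on constants may depend on $y$ and $\kappa$.

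For a direction $e$ at $q\in P\cup\{y\}$, put
\[
f_e=\frac1{4\pi}\ \text{ if }q=y,\qquad f_e=\sum_{\sigma\in\mathcal S\text{ ending at }q}T_{\sigma,e}g_\sigma\ \text{ if }q\in P .
\]
If $e$ is the initial direction of $\sigma\in\mathcal S$, then by construction
\begin{equation}\label{recursion}
g_\sigma=e^{-\kappa|\sigma|\cosh s}f_e .
\end{equation}
On the tangent cone at $q$ define
\[
u_q(r,e)=\int_\cC e^{-\kappa r\cosh s}f_e(s)\d s .
\]
Then $G(x)$ is the sum of $u_q(r,e)$ over all segments from some $q\in P\cup\{y\}$ to $x$, where $r$ and $e$ are the length and initial direction of the segment.

We have $u_y=\frac1{2\pi}K_0(\kappa r)$. For $q\in P$, Lemma \ref{Tlemma}(i) shows that $f_e$ is bounded in $L^1\cap L^2$, uniformly in $e$, so $|u_q|\lesssim e^{-\kappa r}$. By \eqref{G}, $G$ belongs to $L^2$ and is bounded outside every neighbourhood of $y$.

\medskip\noindent\emph{Step 2: the functions $u_q$ near a ray.}
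Let $f_e^+$ and $f_e^-$ be the limits of $f_{e'}$ as $e'\to e$ from the right and from the left. By Lemma \ref{Tlemma}(iii),
\begin{equation}\label{jump}
f_e^\pm=f_e-\sum_{\sigma\in\mathcal S:\ \sigma^\pm=e}\Pi_{\pm\pi}g_\sigma .
\end{equation}
Take positively oriented Cartesian coordinates with $e$ as the positive $x_1$-axis. For $f\in L^2(\cC)+L^\infty(\cC)$ put
\[
W[f](x)=\int_\cC e^{-\kappa(x_1\cosh s+\i x_2\sinh s)}f(s)\d s,\qquad|\arg(x_1+\i x_2)|<\tfrac\pi8 .
\]
This is a smooth solution of $(-\Delta+\kappa^2)W=0$, which decays exponentially together with its derivatives. We claim that
\begin{equation}\label{beam}
\begin{gathered}
u_q=W[f_e^+]\ \text{ in a thin sector to the right of }e,\\
u_q=W[f_e^-]\ \text{ in a thin sector to the left of }e.
\end{gathered}
\end{equation}
Indeed, parametrize the directions at $q$ by a real angle $\phi$. By \eqref{T}, the amplitude in the direction $\phi$ is $\mathcal F(\phi+\i s)$ for a single function $\mathcal F$. This function is holomorphic off the curves $\phi'+\i\cC$ that correspond to the directions $\sigma^\pm$, and bounded at a positive distance from them. For the other directions,
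\[
u_q(r,\phi)=-\i\int_{\phi+\i\cC}e^{-\kappa r\cos(\omega-\phi)}\mathcal F(\omega)\d\omega .
\]
Translate the contour horizontally towards the curve of $e$, and pass to the limit by Lemma \ref{Tlemma}(iii). This gives \eqref{beam}.

\medskip\noindent\emph{Step 3: the jumps cancel.}
Let $\mathcal E_q$ be a non-empty finite set of directions at $q$. We require it to contain the initial directions of all $\sigma\in\mathcal S$ starting at $q$, and the directions $\sigma^\pm$ for all $\sigma\in\mathcal S$ ending at $q$. It divides the tangent cone into open sectors. On each sector the exponential map is a local isometry into $M^\circ$, and by \eqref{beam} $u_q$ solves $(-\Delta+\kappa^2)u_q=0$ and is smooth up to the bounding rays.

Let $\ell^\pm(e)$ be the infinite ray that starts in the direction $e$ and, whenever it reaches $P$ along a segment $\sigma$, continues in the direction $\sigma^\pm$. The ray $e$ is mapped to $\ell^+(e)$ as the boundary of the sector on its right, and to $\ell^-(e)$ as the boundary of the sector on its left.

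Let $\varphi\in C_0^\infty(M^\circ;\mathcal L)$. It vanishes near $P$, so its pull-back to each sector is smooth up to the boundary, with bounded derivatives. With $\varphi$ pulled back along $\ell^\pm(e)$, put
\[
\Phi^\pm(e,f)=\int_0^\infty\big(\partial_2W[f]\,\bar\varphi-W[f]\,\partial_2\bar\varphi\big)(x_1,0)\d x_1 .
\]
By Step 1, the integral of $G$ against a test section is the sum over $q$ of the integrals of $u_q$ against its pull-back. Green's formula in each sector therefore gives
\begin{equation}\label{green}
\big(G,(H_M+\kappa^2)\varphi\big)-\overline{\varphi(y)}=\sum_q\sum_{e\in\mathcal E_q}\big(\Phi^+(e,f_e^+)-\Phi^-(e,f_e^-)\big).
\end{equation}
By \eqref{jump}, the right side equals
\[
\sum_q\sum_{e\in\mathcal E_q}\big(\Phi^+(e,f_e)-\Phi^-(e,f_e)\big)-\sum_{\sigma\in\mathcal S}\big(\Phi^+(\sigma^+,\Pi_\pi g_\sigma)-\Phi^-(\sigma^-,\Pi_{-\pi}g_\sigma)\big).
\]
If the ray in the direction $e$ never meets $P$, then $\ell^+(e)=\ell^-(e)$ and its term in the first sum vanishes. Otherwise $e$ is the initial direction of exactly one $\sigma\in\mathcal S$, and the two integrals agree along $\sigma$. Moving the origin to the end of $\sigma$ multiplies the amplitude by $e^{-\kappa|\sigma|\cosh s}$. So by \eqref{recursion}, what remains is exactly the term of $\sigma$ in the second sum. Hence \eqref{green} vanishes, that is, $(\nabla^*\nabla+\kappa^2)G=\delta_y$ in $M^\circ$.

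\medskip\noindent\emph{Step 4: the boundary condition at $P$.}
Let $G_0$ be $\frac1{2\pi}K_0(\kappa\operatorname{dist}(\cdot,y))$, smoothly cut off to a small disc about $y$. Then $(\nabla^*\nabla+\kappa^2)G_0=\delta_y-h$ with $h\in C_0^\infty(M^\circ;\mathcal L)$. The section $w=G-G_0$ solves $(\nabla^*\nabla+\kappa^2)w=h$, so it is smooth on $M^\circ$. By Step 1 it is bounded and in $L^2$.

Choose cut-offs $\zeta_j\in C_0^\infty(M^\circ)$ with $0\le\zeta_j\le1$ and $\zeta_j\to1$, such that $|\nabla\zeta_j|\lesssim j$ within distance $1/j$ of $P$ and $|\nabla\zeta_j|\lesssim1$ elsewhere. Then
\[
\|\nabla(\zeta_jw)\|_2^2+\kappa^2\|\zeta_jw\|_2^2=\operatorname{Re}(h,\zeta_j^2w)+\|w\nabla\zeta_j\|_2^2\lesssim1 .
\]
Thus $w$ lies in the form domain, and $w=(H_M+\kappa^2)^{-1}h$. For $f\in C_0^\infty(M^\circ;\mathcal L)$ and $v=(H_M+\kappa^2)^{-1}f$, which is smooth on $M^\circ$, we conclude that
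\[
(G,f)=(h,v)+\big(G_0,(H_M+\kappa^2)v\big)=\overline{v(y)} .
\]
So $G$ is the kernel of $(H_M+\kappa^2)^{-1}$. This completes the proof of Proposition \ref{expansion}, and with it the proof of Theorem \ref{main}.\qed

\appendix
\section{The proof of Lemma \ref{hankel}}\label{app}

In this appendix $\Gamma$ is Euler's function. We use the following classical facts \cite{Wa}, valid for $z\in\Sigma$.
\begin{itemize}
\item For $\nu\ge0$, $\Hk_\nu$ has no zeros with $\Im z\ge0$, and $|e^{-\i z}\Hk_\nu(z)|\le C_\nu|z|^{-1/2}$ for $|z|\ge\frac12$.
\item $\Hk_\nu(z)=\frac1{\pi\i}\Gamma(\nu)(z/2)^{-\nu}(1+o(1))$, both as $z\to0$ for fixed $\nu>0$, and as $\nu\to\infty$ uniformly for bounded $z$. Also $\Hk_0(z)=\frac{2\i}\pi\log z+O(1)$ and $z(\Hk_0)'(z)=O(1)$ as $z\to0$.
\item For $\nu\ge0$,
\[
\Hk_\nu(z)=\frac{2e^{\i z}\,\Psi_\nu(z)}{\i\sqrt\pi\,\Gamma(\nu+\frac12)(2z)^\nu},\qquad\Psi_\nu(z)=\int_0^\infty e^{-\tau}\tau^{\nu-\frac12}(\tau-2\i z)^{\nu-\frac12}\d\tau .
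\]
\end{itemize}
By the first two facts and compactness, we can choose $\epsilon$ so that, for $z=\lambda\rho$ with $\lambda\in S$ and all $\nu=\nu_m>0$,
\begin{equation}\label{size}
|\Hk_\nu(z)|\sim\Gamma(\nu)|z/2|^{-\nu},\qquad|\Psi_\nu(z)|\sim\Gamma(2\nu),\qquad|\Hk_0(z)|\sim1+|\log|z||.
\end{equation}
The second relation is the first one rewritten with the duplication formula.

(i) The recurrence relation gives $\mu_m-\nu=-z\Hk_{\nu-1}(z)/\Hk_\nu(z)$. By \eqref{size} this is $O(|z|^2/\nu)$ for $\nu\ge2$. For each of the remaining orders it is bounded and tends to $0$ with $z$. For $z>0$ the Wronskian gives $\Im\mu_m=-2/(\pi|\Hk_\nu(z)|^2)$.

(ii) Let $\varrho=r/\rho\ge2$ and $\nu\ge\frac12$. Since $|\tau-2\i\varrho z|\le\frac\varrho2(\tau+4|z|)$, we have $|\Psi_\nu(\varrho z)|\le(\varrho/2)^{\nu-1/2}e^{4|z|}\Gamma(2\nu)$. Hence
\[
|e^{-\i\lambda r}h_m|\lesssim\varrho^{-\nu}\frac{|\Psi_\nu(\varrho z)|}{|\Psi_\nu(z)|}\lesssim2^{-\nu}\varrho^{-1/2}\lesssim2^{-\nu}(1+|\lambda|r)^{-1/2}.
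\]
For $\nu<\frac12$ the bound holds for all $r\ge\rho$. Indeed, $|\Hk_\nu(\lambda r)|\lesssim|\Hk_\nu(z)|$ if $|\lambda|r\le1$. If $|\lambda|r\ge1$, we use the large argument bound and $|\Hk_\nu(z)|\gtrsim1$.

(iii) Combine \eqref{size} with $|J_\nu(z)|\le|z/2|^\nu e^{|z|}/\Gamma(\nu+1)$.

(iv) Assume $r\ge r'$. If $|\lambda|L\ge1$, apply the large argument bound to $\Hk_0(\lambda r)$, and the case $\nu=0$ of (ii) to $\Hk_0(\lambda r')/\Hk_0(z)$. Now let $|\lambda|L\le1$. Then $\Hk_0(\lambda r)$ and $\Hk_0(\lambda r')$ are $O(|\Hk_0(z)|)$. The operator $\lambda\partial_\lambda$ maps each of the three Hankel functions to a bounded function, and $J_0(z)$ to $O(|z|^2)$. So every term in the product rule is bounded.\qed

\end{document}
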